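\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
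\theoremstyle{definition}
\newtheorem{Def}[Theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Optimal approximation at every target]{Optimal rates of approximation\\ by lattice orbits at every target}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a lattice in a Lie group $G$. Ghosh, Gorodnik and Nevo showed that any prescribed point of $G/H$ is approximated by almost every $\Gamma$-orbit at the pigeonhole rate, provided that $H$ is tempered on $L^2_0(\Gamma\backslash G)$. We prove the same conclusion, still for every target, with temperedness replaced by an arbitrary spectral gap, whenever $H$ is simple of real rank one and normally generates $G$. We also prove it for the variety of $n\times n$ matrices of determinant one, for all $n$ and all lattices. It fails for certain other stabilisers of higher rank. The proof follows the entropy of a random walk started in a small ball: either the position of the walk reveals its recent past, and entropy grows at the maximal rate, or different pasts overlap, and transversality bounds the density.
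\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Optimal exponents at a prescribed target}\label{sec:intro}

The aim of this paper is to determine how fast a typical orbit of a lattice $\Gamma\subset G$ on $X=G/H$ approaches a target $x_0$ which is fixed in advance, and which may be rational or otherwise special. Throughout, $G$ is a closed connected subgroup of $\SL_{n_0}(\R)$, $H$ is a closed unimodular subgroup, $\|\cdot\|$ is the operator norm, and $\dist$ is a Riemannian distance on $X$. We put
$$
d=\dim X\ge 1,\qquad a(H)=\limsup_{R\to\infty}\frac{\log m_H(\{h\in H:\|h\|\le R\})}{\log R}.
$$

\begin{Def}[\cite{GGN}]
The exponent $\kappa_\Gamma(x,x_0)$ is the infimum of those $\zeta>0$ for which
$$
\dist(\gamma^{-1}x,x_0)\le\epsilon,\qquad \|\gamma\|\le\epsilon^{-\zeta}
$$
is solvable in $\gamma\in\Gamma$ for all sufficiently small $\epsilon$.
\end{Def}

Ghosh, Gorodnik and Nevo \cite{GGN} proved the pigeonhole bound $\kappa_\Gamma\ge d/a(H)$ for almost every pair. For regular volume growth, their main theorem reads
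\begin{equation}\label{eq:GGN}
\kappa_\Gamma(x,x_0)\le\frac1{2\theta}\cdot\frac{d}{a(H)}\qquad\text{for every $x_0$ and almost every $x$,}
\end{equation}
where $\theta\in(0,\frac12]$ is the rate in the mean ergodic theorem for $H$ on $\Gamma\backslash G$. The two bounds meet only in the tempered case $\theta=\frac12$, a condition which is often false or unknown. We remove the factor $1/2\theta$ in the following situations, keeping the quantifiers of \eqref{eq:GGN}.

\begin{Theorem}\label{thm:main}
Let $\Gamma$ be a lattice in $G$, and suppose that one of the following holds.
\begin{enumerate}
\item The identity component $H^\circ$ has finite index in $H$ and is simple of real rank one, its Lie algebra lies in no proper ideal of the Lie algebra of $G$, and $H^\circ$ has a spectral gap on $L^2_0(\Gamma\backslash G)$.
\item $H=\SL_n(\R)$ with $n\ge3$, and $G$ is $\SL_n(\R)\times\SL_n(\R)$ (with $H$ diagonal), $\SL_n(\C)$ or $\SL_n(\R)\ltimes\mathfrak{sl}_n(\R)$, in its natural representation on $\R^{2n}$.
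\end{enumerate}
Then for every $x_0\in X$ and almost every $x\in X$,
$$\kappa_\Gamma(x,x_0)=\frac d{a(H)}.$$
\end{Theorem}

When $G$ is simple, the last two conditions in (1) are automatic. The lattice need not be arithmetic or cocompact, and the size of the gap is irrelevant. In \S\ref{sec:bounds} we allow more general stabilisers, find the order of magnitude of the number of solutions, and bound the Hausdorff dimension of the exceptional set. We begin with some examples. In each corollary the stated value holds for \emph{every} target $x_0$ and almost every $x$.

\subsection{Lorentzian quadratic forms}

\begin{Cor}\label{cor:forms}
Let $n\ge3$. For any lattice in $\SL_n(\R)$, acting on the quadratic forms of signature $(n-1,1)$ and determinant $-1$,
$$\kappa_\Gamma(x,x_0)=\frac{(n-1)(n+2)}{2(n-2)}.$$
\end{Cor}

For ternary forms this is the exponent $5$ found in \cite{GGN}. For $\Gamma=\SL_n(\Z)$ and $n\ge5$, the right side of \eqref{eq:GGN} is too large by a factor of at least $(n-2)/2$.

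\subsection{Hyperboloids and spaces of frames}

\begin{Cor}\label{cor:frames}
Let $2\le k<n$. For any lattice in $\SO(n,1)^\circ$, acting on $\SO(n,1)^\circ/\SO(k,1)^\circ$,
$$\kappa_\Gamma(x,x_0)=\frac{n(n+1)-k(k+1)}{2(k-1)}.$$
In particular, the exponent on the one-sheeted hyperboloid is $n/(n-2)$.
\end{Cor}

\subsection{Inhomogeneous approximation in the complex plane}

\begin{Cor}\label{cor:bianchi}
Let $\mathcal I$ be the ring of integers of any imaginary quadratic field. For $\SL_2(\mathcal I)\ltimes\mathcal I^2$ acting on $\C^2$, we have $\kappa_\Gamma(x,x_0)=1$.
\end{Cor}

In \cite{GGN} this is proved for four fields for which Selberg's conjecture is known at level one, and is left open in general.

\subsection{Matrices of determinant one}

\begin{Cor}\label{cor:det}
Let $n\ge2$. For any lattice in $\SL_n(\R)\times\SL_n(\R)$, acting on the matrices of determinant one by left and right multiplication,
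$$\kappa_\Gamma(x,x_0)=\frac{n+1}{n}.$$
\end{Cor}

The case of irreducible lattices with $n=3$ is in \cite{GGN}, where the case $n>3$ is posed as an open problem. See \cite{GGN2} for earlier bounds.

\subsection{An obstruction in higher rank}
One might hope that a spectral gap always gives the pigeonhole exponent at every target. This is false.

\begin{Prop}\label{prop:counter}
In the following cases, $\kappa_\Gamma(x,x_0)\ge1>d/a(H)$ for every integral $x_0$ and every non-integral $x$.
\begin{enumerate}
\item $\SL_n(\Z)\ltimes\Z^n$ acting on $\R^n$, for $n\ge3$.
\item The integral points of $\SO(p+1,p)^\circ$ acting on the quadric on which the standard form equals $1$, for $p\ge4$.
\end{enumerate}
\end{Prop}

Thus the rank hypothesis cannot be dropped from Theorem \ref{thm:main}(1), even for simple $G$. We do not determine the exponent at the worst target for a general stabiliser of higher rank. Our argument also does not cover isometric actions, and it does not give the logarithmic refinements available in the tempered case.

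\subsection{Earlier work}
We add a few comments on the literature.
\begin{enumerate}
\item Ghosh and Kelmer \cite{GK} extended \eqref{eq:GGN} to general shrinking targets, with the same dependence on $\theta$. To our knowledge, \eqref{eq:GGN} has remained the best general bound for a prescribed target.
\item Jana and Kamber \cite{JK} and Fr\k{a}czyk, Gorodnik and Nevo \cite{FGN} obtained optimal exponents without temperedness for certain isometric actions of arithmetic lattices, using automorphic density estimates. That method averages over the target, so it concerns almost every pair $(x,x_0)$. The difference between the two problems, and the possibility of obstructions at special points, are emphasised in \cite{JK}.
\item Our proof uses Furstenberg's boundary entropy \cite{Fu}, and averages over scales in the manner of Hochman and Shmerkin \cite{HS}. The principle that smoothness along transversal directions forces full smoothness appears in the work of Tsujii \cite{Ts} and of Brown, Lee, Obata and Ruan \cite{BLOR}, in the multilinear Kakeya inequality \cite{BCT,Gu}, and for Carnot groups in \cite{DMMPR}. Using a spectral gap only to pass from a large set to a nearly full one is also familiar; see \cite{FGN,BH}.
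\end{enumerate}

\subsection{Organisation}
Section \ref{sec:set} fixes the assumptions and states the entropy estimate which replaces temperedness. Section \ref{sec:bounds} derives the bounds on the exponent from it, and Section \ref{sec:entropy} proves it. Section \ref{sec:examples} returns to the examples.

\section{Notation and general set-up}\label{sec:set}

\subsection{Outline}
By duality, we must show that an $\epsilon$-neighbourhood of a piece of an $H$-orbit in $Y=\Gamma\backslash G$ spreads under $H$ as fast as volume permits. We run a random walk from this neighbourhood, and ask what its present position reveals about the direction from which it came. If the direction is determined, the density decreases at the largest possible rate. If it is not, the density is locally a mixture of pieces stretched in different directions. Such a mixture is smooth in all of these directions at most scales, and this shows that the density is already as small as we need.

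\subsection{Assumptions}
Let $m_Y$ be the invariant probability measure on $Y$, and $m_G$ the corresponding Haar measure. Let $S\subset H$ be a connected non-compact simple Lie subgroup, and let $\fs\subset\fh\subset\fg$ be the Lie algebras.

\smallskip\noindent{\bf Assumption 1:} {\it generation.} No proper ideal of $\fg$ contains $\fs$.

\smallskip\noindent{\bf Assumption 2:} {\it spectral gap.} $S$ has no almost invariant vectors in $L^2_0(Y)$.

\smallskip\noindent{\bf Assumption 3:} {\it type.} One of the following holds.
\begin{itemize}
\item[(R)] $S$ has real rank one.
\item[(D)] $S=H=\SL_n(\R)$ and $G=\SL_n(\R[\mathbf i])\subset\SL_{2n}(\R)$, where $n\ge3$ and $\R[\mathbf i]$ is the two-dimensional algebra with $\mathbf i^2\in\{1,-1,0\}$.
\end{itemize}

The groups in (D) are those of Theorem \ref{thm:main}(2). They satisfy Assumption 1, and also Assumption 2, since $S$ has property (T) and is ergodic on $Y$ by the Mautner phenomenon. For semisimple $G$, Assumption 1 always implies Assumption 2. Indeed, $G$ has a spectral gap on $L^2_0(Y)$ \cite{BC}, and the gap passes to subgroups whose projections to all simple factors have non-amenable closure \cite[Theorem C]{Sh}.

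\subsection{The boundary}
Fix an Iwasawa decomposition $S=KAN$, an $S$-invariant complement $V$ to $\fh$ in $\fg$, and a $K$-invariant inner product on $\fg$ whose closed unit ball $\BB$ is embedded by $\exp$. In case (D) we take $V=\mathbf i\,\mathfrak{sl}_n(\R)$.

In case (R), let $A_0$ be the element of the positive Weyl chamber on which the simple root equals $1$. In case (D), let $A_0=\diag(1,\dots,1,1-n)$. Put $a_t=\exp(tA_0)$. For an $S$-module $M$, let $M_\lambda$ be the $\lambda$-eigenspace of $A_0$, and let $M_{\ge\lambda}=\bigoplus_{\lambda'\ge\lambda}M_{\lambda'}$. Let $\chi$ be the largest eigenvalue of $A_0$ on $\R^{n_0}$. Then
$$
a(S)=\varrho/\chi,\qquad\text{where}\quad\varrho=\sum_{\lambda>0}\lambda\dim\fs_\lambda .
$$
In case (R) this follows from the Cartan integration formula. In case (D) we have $\varrho=n(n-1)$ and $\chi=1$; see \cite{DRS}.

Let $Q$ be the parabolic subgroup with Lie algebra $\fs_{\ge0}$, and let $\partial=S/Q$. This is a sphere in case (R), and the projective space of hyperplanes in $\R^n$ in case (D). Let $\cM$ be the compact space of probability measures on $\partial$. For a $Q$-invariant subspace $\fu\subset\fg$, a point $\omega=gQ$ and $\nu\in\cM$, put
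$$
\fu(\omega)=\Ad(g)\fu,\qquad W(\fu,\nu)=\sum_{\omega\in\supp\nu}\fu(\omega).
$$
The space $W(\fu,\nu)$ is the range of the $\nu$-average of the orthogonal projections onto $\fu(\omega)$. Hence it is Borel in $\nu$, and its dimension is lower semicontinuous.

A \emph{Schubert set} is a non-empty closed subset $Z\subset\partial$ invariant under some conjugate of $AN$. By the Bruhat decomposition, it is a point or all of $\partial$ in case (R), and a projective subspace in case (D). The translates of $Z$ form a flag manifold $\mathcal F$ of $S$, possibly a single point. Let $m_{\mathcal F}$ be its $K$-invariant probability measure, and define the cocycle
$$
c(g,Z)=\log\frac{d(g_*m_{\mathcal F})}{dm_{\mathcal F}}(gZ).
$$
For almost every $Z'\in\mathcal F$, the ratio $c(a_t,Z')/t$ converges boundedly as $t\to\infty$ to a constant $e(Z)$, where
\begin{equation}\label{eq:e}
e(\partial)=0,\qquad e(\text{point})=\varrho,\qquad e(Z)=n\codim Z\ \text{ in case (D)}.
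\end{equation}
Indeed, in case (R) the cocycle on $\partial$ is $\varrho$ times the Busemann cocycle. In case (D), if $Z=\PP(E)$ with $E\subset(\R^n)^*$, then $c(g,Z)=n\log|\det(g|_E)|$, and the eigenvalues of $A_0$ on $(\R^n)^*$ are $n-1,-1,\dots,-1$.

\subsection{The random walk}\label{sec:walk}
Let $L$ be a large step length. Let $\mu$ be the law of $ka_Lbk'$, where $k,k',b$ are independent, $k$ and $k'$ are uniform in $K$, and $b$ has a fixed smooth compactly supported density on $S$. Thus $\mu$ is smooth and bi-$K$-invariant, and $\|h\|\le C_0e^{\chi L}$ on its support, with $C_0$ independent of $L$. For a Schubert set $Z$, the number
$$
e_L(Z)=\frac1L\int c(h,Z)\,d\mu(h)
$$
depends only on $\mathcal F$, and tends to $e(Z)$ as $L\to\infty$.

Fix $\beta\in(0,1]$. Let $s$ be a large parameter, let $\epsilon=e^{-\beta s}$, and let $y_0\in Y$. Take independent random variables $v,h_0,h_1,h_2,\dots$ as follows. The vector $v$ has a fixed smooth density on $V$, supported in $\BB$. The element $h_0$ has a fixed smooth compactly supported density on $H$, and has law $\mu$ in case (D). The elements $h_1,h_2,\dots$ have law $\mu$. Put
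$$
g_j=h_j\cdots h_1,\qquad z_0=y_0\exp(\epsilon v)h_0^{-1},\qquad z_j=z_0g_j^{-1},\qquad\omega_j=g_jQ .
$$
We call this the walk with \emph{centre} $y_0$ and \emph{radius} $\epsilon$. Let $f_j$ be the density of $z_j$ with respect to $m_Y$.

The following estimate says that the walk fills $Y$, up to a subexponential factor, at the earliest time that volume allows.

\begin{Theorem}\label{thm:entropy}
Suppose that Assumptions 1 and 3 hold, and let $\beta=1$. For every $\eta>0$ there is $T\le d/\varrho+\eta$ such that, for every sufficiently large $L$ and $j=\lfloor Ts/L\rfloor$,
$$
\PP\big(f_j(z_j)\le e^{\eta s}\big)\to1\qquad\text{as }s\to\infty,
$$
uniformly for $y_0$ in compact sets.
\end{Theorem}

\section{Bounding the exponent at every target}\label{sec:bounds}

In this section Assumptions 1--3 are in force, and we write
$$
\cN(x,x_0;\epsilon,R)=\#\{\gamma\in\Gamma:\ \dist(\gamma^{-1}x,x_0)\le\epsilon,\ \|\gamma\|\le R\}.
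$$

\subsection{The lower bound}

\begin{Theorem}\label{thm:lower}
For every $x_0$, almost every $x$, and all $\zeta,\eta>0$, we have $\cN(x,x_0;\epsilon,\epsilon^{-\zeta})\le\epsilon^{d-a(H)\zeta-\eta}$ for all small $\epsilon$. In particular, $\kappa_\Gamma(x,x_0)\ge d/a(H)$.
\end{Theorem}

\begin{proof}
This is the usual first moment argument. Write $x_0=g_0H$ and $x=gH$, with $g$ in a compact set $\Omega\subset G$. If $\gamma$ is counted by $\cN(x,x_0;\epsilon,R)$, then $\gamma^{-1}g=g_0\exp(w)h^{-1}$ with $w\in V$, $h\in H$, $|w|\ll\epsilon$ and $\|h\|\ll R$. These elements form a set of Haar measure $\ll\epsilon^dR^{a(H)+o(1)}$. By unfolding, the same bound holds for $\int_\Omega\cN(gH,x_0;\epsilon,R)\,dm_G(g)$. Apply Markov's inequality and the Borel--Cantelli lemma for dyadic $\epsilon$ and rational $\zeta,\eta$, and conclude by monotonicity.
\end{proof}

\subsection{The upper bound}

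\begin{Theorem}\label{thm:upper}
For every $\zeta>d/a(S)$ there is $c>0$ with the following property. If $\Omega\subset X$ is compact and $\epsilon$ is small enough in terms of $\Omega$ and $\zeta$, then for all $x_0\in\Omega$,
\begin{equation}\label{eq:bad}
\vol\{x\in\Omega:\ \cN(x,x_0;\epsilon,\epsilon^{-\zeta})=0\}\le\epsilon^c .
\end{equation}
For every $x_0\in X$, the set $\{x:\kappa_\Gamma(x,x_0)>\zeta\}$ has Hausdorff dimension less than $d$. In particular, $\kappa_\Gamma(x,x_0)\le d/a(S)$ for almost every $x$.
\end{Theorem}

\begin{proof}
Write $\zeta=d\chi/\varrho+3\eta_0$. Let $\mathcal O$ be a compact symmetric neighbourhood of the identity in $S$ on which $\log\|\cdot\|\le1$. By Assumption 2, averaging over $\mathcal O$ has norm at most some $\vartheta\in(0,1)$ on $L^2_0(Y)$. Choose $\eta>0$ with $\chi\eta<\eta_0$ and $\eta<\eta_0\log(1/\vartheta)$. Apply Theorem \ref{thm:entropy} with $\epsilon=e^{-s}$ and $y_0=\Gamma g_0$, where $x_0=g_0H$ and $g_0$ is bounded. Take $L$ so large that
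$$\|g_j\|\le(C_0e^{\chi L})^j\le e^{(\zeta-2\eta_0)s}.$$

The set $E=\{f_j>0\}$ has measure at least $\frac12e^{-\eta s}$. Let $k=\lceil\eta_0s\rceil$ and $E'=Y\setminus E\mathcal O^k$. The $k$-fold average of $1_E$ vanishes on $E'$, so
$m_Y(E)m_Y(E')\le\vartheta^k\sqrt{m_Y(E)m_Y(E')}$. Hence $m_Y(E')\le2\vartheta^{\eta_0s}$.

Let $x=gH$ with $g$ bounded and $\Gamma g\notin E'$. Then $g=\gamma g_0\exp(\epsilon w)h^{-1}$ with $\gamma\in\Gamma$, $|w|\le1$, $h\in H$ and $\|h\|\ll\epsilon^{-\zeta+\eta_0}$. Therefore $\dist(\gamma^{-1}x,x_0)\ll\epsilon$ and $\|\gamma\|\ll\epsilon^{-\zeta+\eta_0}$. The map $G\to Y$ has bounded multiplicity on compact sets. After rescaling $\epsilon$ by a constant, we obtain \eqref{eq:bad} with any $c<\eta_0\log(1/\vartheta)$.

If $\kappa_\Gamma(x,x_0)>\zeta$, then $\cN(x,x_0;2\epsilon,\epsilon^{-\zeta})=0$ for infinitely many dyadic $\epsilon$. Put $r=\epsilon^{2+n_0\zeta}$. Since $\|\Ad(\gamma^{-1})\|\ll\|\gamma\|^{n_0}$, we then have $\cN(x',x_0;\epsilon,\epsilon^{-\zeta})=0$ for all $x'$ within distance $r$ of $x$. By \eqref{eq:bad}, the points $x$ of a compact set which arise from a given $\epsilon$ are covered by $O(\epsilon^cr^{-d})$ balls of radius $2r$. Summing over dyadic $\epsilon$ shows that the Hausdorff dimension is less than $d$.
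\end{proof}

\subsection{Optimality and the number of solutions}
If $S$ is normal and cocompact in $H$, then $a(S)=a(H)$. The next statement therefore contains Theorem \ref{thm:main}.

\begin{Theorem}\label{thm:optimal}
Suppose that $a(S)=a(H)=a$. Then for every $x_0$ and almost every $x$ we have $\kappa_\Gamma(x,x_0)=d/a$, and for every $\zeta>d/a$,
$$
\cN(x,x_0;\epsilon,\epsilon^{-\zeta})=\epsilon^{d-a\zeta+o(1)}\qquad\text{as }\epsilon\to0 .
$$
\end{Theorem}

\begin{proof}
Only the lower bound for $\cN$ remains. Let $d/a<\zeta'<\zeta$ and $\epsilon'=\epsilon^{\zeta/\zeta'}$. The $\epsilon$-ball around $x_0$ contains $\gg(\epsilon/\epsilon')^d$ disjoint closed $\epsilon'$-balls. Apply \eqref{eq:bad} with $\epsilon',\zeta'$ to each of their centres, and use Markov's inequality. For $x$ in a compact set, outside a set of volume $2(\epsilon')^c$, at least half of these balls contain a point $\gamma^{-1}x$ with $\|\gamma\|\le\epsilon^{-\zeta}$. Now apply the Borel--Cantelli lemma for dyadic $\epsilon$ and rational $\zeta,\zeta'$, use monotonicity, and let $\zeta'\to d/a$.
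\end{proof}

\section{Entropy estimates}\label{sec:entropy}

\subsection{Conventions and first estimates}
We fix $T>0$, put $t_j=jL/s$, and consider only indices with $t_j\le T$. An event holds \emph{with high probability} if, for fixed $L$, its probability tends to $1$ as $s\to\infty$, uniformly in $j$ and for $y_0$ in any compact set. The letter $\iota$ denotes a positive quantity, not always the same, which depends only on $L$, $T$ and the groups, and which tends to $0$ as $L\to\infty$.

Let $\Lambda_j=f_jm_Y$ be the law of $z_j$. Let $\nu_j\in\cM$ be the conditional law of $\omega_j$ given $z_j$; it is a function of $z_j$. Given $(t,\nu)\in[0,T]\times\cM$, we say that an inequality holds \emph{near $(t,\nu)$} if there is a neighbourhood $\mathcal U$ of $(t,\nu)$ such that, with high probability, either the inequality holds or $(t_j,\nu_j)\notin\mathcal U$.

We shall use four facts.

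\smallskip\noindent{\it Regularity.} The map $(w,h)\mapsto\exp(w)h^{-1}$ is a chart of $G$ near any compact subset of $\{0\}\times H\subset V\times H$, and right translation by $H$ preserves $w$. Write $Xf$ for the derivative of $f$ under right translation in the direction $X=X_\fh+X_V$. Then
\begin{equation}\label{eq:reg}
\begin{gathered}
\|f_j\|_\infty\le\|f_0\|_\infty\ll\epsilon^{-d},\qquad\|Xf_0\|_\infty\ll\epsilon^{-d-1}|X|,\\
\|Xf_0\|_1\ll|X_\fh|+\epsilon^{-1}|X_V| .
\end{gathered}
\end{equation}
The last quantity also bounds the total variation distance between the laws of $z_0$ and $z_0\exp X$.

\smallskip\noindent{\it Recurrence.} Benoist and Quint \cite{BQ1} proved the following. Consider a random walk on a finite volume quotient of a real Lie group, whose step law has compact support generating a group with semisimple Zariski closure under $\Ad$. Then the laws of the walk at all times, for all starting points in a compact set, form a tight family. Hence, for fixed $L$ and $y_0$ in a compact set, the measures $\Lambda_j$ are tight.

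\smallskip\noindent{\it Expansion.} Let $M$ be $\fh$, $V$ or $\fg$, and let $\lambda$ be an eigenvalue of $A_0$ on $M$. With high probability,
\begin{equation}\label{eq:expand}
|\Ad(g_j)^{-1}X|\le e^{(-\lambda t_j+\iota)s}|X|\qquad\text{for all }X\in M_{\ge\lambda}(\omega_j).
\end{equation}
To see this, consider the logarithm of the norm of the inverse of the map $\Ad(h_i):M_{\ge\lambda}(\omega_{i-1})\to M_{\ge\lambda}(\omega_i)$. By $K$-invariance these variables are independent and identically distributed, and they are $O(L)$. For almost every $\omega$, the space $M_{\ge\lambda}(\omega)$ is transversal to the sum of the lower eigenspaces, so $a_L$ expands it by a factor $\gg_\omega e^{\lambda L}$. By Fatou's lemma the mean is at most $(-\lambda+\iota)L$, and \eqref{eq:expand} follows from the law of large numbers.

\smallskip\noindent{\it Supports.} For random elements $\nu,\nu'$ of $\cM$,
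\begin{equation}\label{eq:supp}
\E[\nu\mid\nu']=\nu'\quad\Longrightarrow\quad\supp\nu\subset\supp\nu'\ \text{ almost surely},
\end{equation}
because $\E[\nu(O)1_{\nu'(O)=0}]=0$ for each $O$ in a countable base. The hypothesis of \eqref{eq:supp} can be tested with continuous functions, so it passes to limits in law.

\subsection{Transversal directions and local dimension}
Let $\fg=\fg'\oplus\fg''$ be an orthogonal decomposition with $\fg'+[\fg',\fg']=\fg$. We allow $\fg''=0$, and call this the Euclidean case. Let $D_r$ be multiplication by $r$ on $\fg'$ and by $r^2$ on $\fg''$. For $r\le1$ put $B(r)=\exp(D_r\BB)$, so that $m_G(B(r))\asymp r^q$ with $q=\dim\fg'+2\dim\fg''$.

By the ball-box theorem \cite{NSW}, the sets $B(r)$ are comparable to the balls of the left-invariant Carnot--Carath\'eodory metric defined by $\fg'$. We write $U(y,r)$ for the balls of the induced metric on $Y$. This metric is uniformly doubling at bounded scales.

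Define $w*_rw_1$ by $\exp(D_rw)\exp(D_rw_1)=\exp(D_r(w*_rw_1))$. By the Campbell--Hausdorff formula, as $r\to0$ this converges locally uniformly to
$$
w*w_1=w+w_1+\tfrac12[w',w_1']'',
$$
where primes denote components. The group $(\fg,*)$ is nilpotent, it is generated by $\fg'$, and Lebesgue measure is its Haar measure.

In the next lemma all objects except $\fu$, $\mathcal C$, $p$ and the decomposition of $\fg$ depend on a suppressed index tending to infinity.

\begin{Lemma}\label{lem:trans}
Let $(z,\omega)$ be a sequence of random elements of $Y\times\partial$ such that the laws $\Lambda$ of $z$ are tight. Let $\nu$ be the conditional law of $\omega$ given $z$. Let $l_0,l_1$ be integers with $l_0\to\infty$ and $l_1-l_0\to\infty$. Let $\fu$ be a $Q$-invariant subspace all of whose translates lie in $\fg'$.

Suppose that for every continuous map $X:\partial\to\fg$ with $X(\cdot)\in\fu(\cdot)$, the total variation distance between the laws of
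$$(z,\omega)\qquad\text{and}\qquad\big(z\exp(2^{-l}X(\omega)),\omega\big)$$
tends to zero, uniformly for $l_0\le l<l_1$. Let $\mathcal C\subset\cM$ be compact, and suppose that either
\begin{enumerate}
\item[(i)] $\fg''=0$ and $\dim W(\fu,\cdot)\ge p$ on $\mathcal C$, or
\item[(ii)] $W(\fu,\cdot)=\fg'$ on $\mathcal C$ and $p=q$.
\end{enumerate}
Then for every $\delta>0$,
$$
\PP\left(\nu\in\mathcal C,\ \ \frac{\Lambda(zB(2^{-l_1}))}{\Lambda(zB(2^{-l_0}))}>2^{-(p-\delta)(l_1-l_0)}\right)\to0 .
$$
\end{Lemma}

\begin{proof}
Let $l$ be uniform in $\{l_0,\dots,l_1-1\}$ and independent of $(z,\omega)$, and put $r=2^{-l}$. It suffices to prove that for every compact $\Omega\subset Y$ and every $\delta>0$,
\begin{equation}\label{eq:onescale}
\PP\left(z\in\Omega,\ \nu\in\mathcal C,\ \frac{\Lambda(zB(r/2))}{\Lambda(zB(r))}\ge2^{-p}+\delta\right)\to0 .
\end{equation}
Indeed, this ratio is at most $1$. So by \eqref{eq:onescale} and tightness, the positive part of $p+\log_2(\text{ratio})$ has expectation $o(1)$ on the event $\nu\in\mathcal C$. Summing over $l$ and applying Markov's inequality gives the lemma.

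\smallskip\noindent{\it Step 1: magnification.} For every fixed $R$ and every finite measure $\xi$ on $Y$, conditionally on $l$,
\begin{equation}\label{eq:doubling}
\E\,\frac{\xi(U(z,Rr))}{\Lambda(zB(r))}\ll_R\xi(Y).
\end{equation}
To see this, cover $U(y,Rr)$ by $O_R(1)$ sets $O$ so small that $O\subset zB(r)$ for all $z\in O$. Then $\int_O\Lambda(zB(r))^{-1}d\Lambda(z)\le1$ for each $O$. Now integrate over $y$ with respect to $\xi$.

Fix a neighbourhood of $0$ in $\fg$ on which $w\mapsto y\exp w$ is injective for all $y\in\Omega$. For $z\in\Omega$, pull back the law of $(z,\omega)$ to $\fg\times\partial$ by the resulting chart $w\mapsto z\exp(D_rw)$, and divide by $\Lambda(zB(r))$. Call this random measure $\Sigma$, and put $\Sigma=0$ if $z\notin\Omega$. By \eqref{eq:doubling}, the expected $\Sigma$-mass of each compact set is bounded. So the laws of $\Sigma$ are tight in the vague topology.

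\smallskip\noindent{\it Step 2: partitions.} For each $i\ge0$, choose a maximal $2^{-i}$-separated subset of $Y$ and an independent radius $R_i$, uniform in $[2^{-i},2^{1-i}]$. Let $\cP_k$ be the partition generated by the balls of radius $R_i$ around the points of the $i$th set, for all $i\le k$. These partitions are nested, and the cells of $\cP_k$ have diameter at most $2^{2-k}$. By doubling, a given ball of radius $\rho$ is split at level $i$ with probability $O(\rho2^i)$. Hence it is split by $\cP_k$ with probability $O(\rho2^k)$.

For given partitions, let $\nu^k$ be the conditional law of $\omega$ given the cell of $\cP_k$ containing $z$. Fix $\varphi\in C(\partial)$ and put $p_k(z)=\int\varphi\,d\nu^k$. This is a bounded martingale in $k$. Its increments are orthogonal, so for fixed $m$,
\begin{equation}\label{eq:mart}
\E|p_{l+m}(z)-p_{l-m}(z)|^2\le\frac{2m\|\varphi\|_\infty^2}{l_1-l_0}\to0 .
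\end{equation}
The same bound holds for $p_l-p_{l-m}$.

\smallskip\noindent{\it Step 3: $\Sigma$ is asymptotically a product.} We claim that for $F\in C_c(\fg)$,
\begin{equation}\label{eq:product}
\Sigma(F\otimes\varphi)-p_l(z)\,\Sigma(F\otimes1)\to0\qquad\text{in probability}.
\end{equation}
Let $F_z$ be $F$ transported to $Y$ by the chart. It is supported in $U(z,Rr)$ for a fixed $R$. Since $*_r$ converges, the oscillation of $F_z$ on the cells of $\cP_{l+m}$ is uniformly small when $m$ is large. By \eqref{eq:doubling} with $\xi=\Lambda$, replacing $\varphi$ by $p_{l+m}$ in the integral defining $\Sigma(F\otimes\varphi)$ therefore causes an expected error which tends to $0$ as $m\to\infty$.

Next replace $p_{l+m}$ by $p_{l-m}$. For fixed $m$ the expected error is $o(1)$, by \eqref{eq:mart} and by \eqref{eq:doubling} with $\xi=|p_{l+m}-p_{l-m}|\Lambda$. Outside an event of probability $O_R(2^{-m})$, the function $p_{l-m}$ is constant on $U(z,Rr)$. Finally, $p_{l-m}(z)-p_l(z)\to0$ in probability. Letting $m\to\infty$ proves \eqref{eq:product}.

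\smallskip\noindent{\it Step 4: the limit.} Pass to any subsequence along which $(\nu,\nu^l,\Sigma)$ converges in law, say to $(\nu_\infty,\nu^*,\Sigma_\infty)$. By \eqref{eq:supp} we have $\supp\nu_\infty\subset\supp\nu^*$. By \eqref{eq:product} we have $\Sigma_\infty=\Sigma^*\otimes\nu^*$ for a Radon measure $\Sigma^*$ on $\fg$.

Let $X$ be as in the hypothesis. Apply \eqref{eq:doubling}, taking for $\xi$ the projection to $Y$ of the variation of the difference of the two laws. For $F\in C_c(\fg\times\partial)$ this gives
$$
\int\big(F(w*_rX(\omega'),\omega')-F(w,\omega')\big)\,d\Sigma(w,\omega')\to0\qquad\text{in probability}.
$$
Hence $\Sigma_\infty$ is invariant under $(w,\omega')\mapsto(w*X(\omega'),\omega')$. Use the product structure, continuity, and a countable dense set of maps $X$. We find that almost surely $\Sigma^*$ is right invariant under $\fu(\omega')$ for every $\omega'\in\supp\nu^*$. The stabiliser of $\Sigma^*$ is a closed subgroup of $(\fg,*)$, so its Lie algebra contains $W(\fu,\nu_\infty)$.

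Suppose that $\nu_\infty\in\mathcal C$. In case (i), $\Sigma^*$ is invariant under a subspace of dimension at least $p$, and we disintegrate it along the cosets. In case (ii), $\Sigma^*$ is a multiple of Lebesgue measure. In both cases
$$
\Sigma^*(D_{1/2}\BB)\le2^{-p}\,\Sigma^*(\BB^\circ)\le2^{-p},
$$
where $\BB^\circ$ is the open ball. The conditions $\nu\in\mathcal C$ and $\Sigma(D_{1/2}\BB\times\partial)\ge2^{-p}+\delta$ define a closed set, which is thus null for the limit law. This proves \eqref{eq:onescale}.
\end{proof}

\subsection{Bounds for the density}
With the Euclidean sets $B(r)$, define for $\tau\ge0$
$$
\phi_j=\frac1s\log f_j(z_j),\qquad\phi_j(\tau)=\frac1s\log\frac{\Lambda_j(z_jB(e^{-\tau s}))}{m_G(B(e^{-\tau s}))}.
$$
Clearly $\phi_j(0)\le o(1)$, and
\begin{equation}\label{eq:lip}
\phi_j(\tau')\le\phi_j(\tau)+q(\tau'-\tau)+o(1)\qquad(\tau\le\tau').
\end{equation}
The directions in which the initial neighbourhood has length at least $e^{-\tau s}$ at time $t$ are recorded by the $Q$-invariant subspace
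$$
\fu_{t,\tau}=\fh_{\ge0}\oplus\bigoplus_{\lambda:\ \lambda t\ge\beta-\tau}V_\lambda .
$$

\begin{Prop}\label{prop:density}
Let $(t,\nu)\in[0,T]\times\cM$.
\begin{enumerate}
\item For every $\tau\ge0$, near $(t,\nu)$,
$$
\phi_j\le\max\left(0,\ \phi_j(\tau)+\int_\tau^\infty\codim W(\fu_{t,\tau'},\nu)\,d\tau'\right)+\iota .
$$
\item Suppose that $\fu\subset\fu_{t,0}$ is $Q$-invariant, and that $W=W(\fu,\nu)$ is $S$-invariant with $W+[W,W]=\fg$. Then $\phi_j\le\iota$ near $(t,\nu)$.
\end{enumerate}
\end{Prop}

\begin{proof}
Fix $\tau_1\ge0$, and let $X$ be a continuous map with $X(\omega)\in\fu_{t,\tau_1}(\omega)$. We have
$$z_j\exp(rX(\omega_j))=z_0\exp\big(r\Ad(g_j)^{-1}X(\omega_j)\big)g_j^{-1}.$$
Condition on $h_1,\dots,h_j$, and use \eqref{eq:reg} and \eqref{eq:expand}. If $t_j$ is close enough to $t$, the laws of $(z_j,\omega_j)$ and $(z_j\exp(rX(\omega_j)),\omega_j)$ differ by $O(re^{(\tau_1+\iota)s})+o(1)$. After enlarging $\iota$, the hypothesis of Lemma \ref{lem:trans} therefore holds at all scales $r\le e^{-(\tau_1+\iota)s}$.

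Apply case (i) of the lemma with $p=\dim W(\fu_{t,\tau_1},\nu)$ and a small compact neighbourhood $\mathcal C$ of $\nu$. Use \eqref{eq:lip} on $[\tau_1,\tau_1+\iota]$. For every $\tau_2\ge\tau_1$ we obtain, near $(t,\nu)$,
\begin{equation}\label{eq:window}
\phi_j(\tau_2)\le\phi_j(\tau_1)+(\tau_2-\tau_1)\codim W(\fu_{t,\tau_1},\nu)+\iota .
\end{equation}

By \eqref{eq:reg}, $\|Xf_j\|_\infty\le e^{\tau_\infty s}|X|$ for all $X\in\fg$ and some fixed $\tau_\infty>\tau$. By recurrence, the set $z_jB(e^{-\tau_\infty s})$ is embedded in $Y$ with high probability. In that case
\begin{equation}\label{eq:finest}
\phi_j\le\max(0,\phi_j(\tau_\infty))+o(1).
\end{equation}
The map $\tau'\mapsto\fu_{t,\tau'}$ is a right-continuous step function with at most $d$ jumps. Summing \eqref{eq:window} over its intervals of constancy in $[\tau,\tau_\infty]$ proves (1).

For (2), define $\phi_j(\tau)$ instead by the sets $B(r)$ attached to $\fg'=W$. Then \eqref{eq:lip} and \eqref{eq:finest} still hold. All translates of $\fu$ lie in $W$, and by semicontinuity $W(\fu,\cdot)=W$ on a neighbourhood of $\nu$. Case (ii) of the lemma gives $\phi_j(\tau_\infty)\le\phi_j(0)+\iota$ near $(t,\nu)$, and (2) follows.
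\end{proof}

\subsection{A comparison principle}
In case (R), decompose $\fh$ and $V$ into irreducible $S$-modules. Let $\fu^\circ$ be the sum of the top eigenspaces of $A_0$ in all the summands, trivial ones included. In case (D), let $\fu^\circ=V_n$. Put
$$
Z(\nu)=\{\omega\in\partial:\ \fu^\circ(\omega)\subset W(\fu^\circ,\nu)\}.
$$
This closed set contains $\supp\nu$, and $W(\fu^\circ,\nu)=\sum_{\omega\in Z(\nu)}\fu^\circ(\omega)$.

\begin{Lemma}\label{lem:schubert}
Let $\nu,\nu'$ be random elements of $\cM$ with the same law. Let $h$ have law $\mu$ and be independent of $\nu$, and suppose that $\E[h\nu\mid\nu']=\nu'$. Then almost surely $Z(\nu)$ is a Schubert set and $Z(\nu')=hZ(\nu)$.
\end{Lemma}

\begin{proof}
Write $W=W(\fu^\circ,\nu)$ and $W'=W(\fu^\circ,\nu')$. By \eqref{eq:supp}, $\Ad(h)W\subset W'$. The two dimensions have the same law, so equality holds almost surely. Hence $Z(\nu')=hZ(\nu)$, and the law of $W$ is $\mu$-stationary.

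We use the following theorem of Benoist and Quint \cite{BQ2}. For a Zariski dense probability measure on a connected semisimple real Lie group, each ergodic stationary measure on the projective space of a finite-dimensional representation is carried by a compact orbit. By the Pl\"ucker embedding and ergodic decomposition, $W$ almost surely has a compact $S$-orbit. The connected split solvable group $AN$ fixes a point of this orbit. So $W$, and with it $Z(\nu)$, is invariant under a conjugate of $AN$.
\end{proof}

The next proposition says that a bound for the density need only be checked at those $\nu$ which produce too little entropy.

\begin{Prop}\label{prop:compare}
Let $\Phi\in C^1([0,T])$ satisfy $\Phi(0)\ge d\beta$. Call $(t,\nu)$ \emph{slow} if $Z(\nu)$ is a Schubert set and $e_L(Z(\nu))<-\Phi'(t)$. Suppose that $\phi_j\le\Phi(t_j)$ near every slow point. Then for every $\delta>0$, with high probability $\phi_j\le\Phi(t_j)+\delta$.
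\end{Prop}

\begin{proof}
Put $\Psi_j=\phi_j-\Phi(t_j)$. Let $u$ be a convex $C^2$ function which vanishes on $(-\infty,0]$ and is positive elsewhere, with $u'\le1$ and $u''$ bounded. Take any sequence $s\to\infty$, with centres in a compact set and indices $J\le Ts/L$. It suffices to show that $\E u(\Psi_J)\to0$ along a subsequence. By \eqref{eq:reg}, $\phi_j\le d\beta+o(1)$ for all $j$. This settles the case $J=o(s)$, so we may assume that $J\asymp s$.

Define
$$
I_j=\log\frac{f_j(z_j)}{f_{j+1}(z_{j+1})},\qquad w_j=u'(\Psi_j).
$$
The weight $w_j$ is a function of $z_j$. From now on let $j$ be uniform in $\{0,\dots,J-1\}$ and independent of the walk. By convexity, $u(\Psi_{j+1})-u(\Psi_j)\le w_{j+1}(\Psi_{j+1}-\Psi_j)$, and so
\begin{equation}\label{eq:telescope}
\E u(\Psi_J)\le-\frac Js\,\E\big[w_{j+1}\big(I_j+L\Phi'(t_j)\big)\big]+o(1).
\end{equation}

Given $j$ and $z_{j+1}=z$, the law of $h_{j+1}$ has density $h\mapsto f_j(zh)/f_{j+1}(z)$ with respect to $\mu$. Its value at $h_{j+1}$ is $e^{I_j}$. For a bounded Borel function $\psi$ on $\supp\mu\times\cM$, put
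$$\tilde\psi(h,\nu)=\psi(h,\nu)-\log\int e^{\psi(h',\nu)}d\mu(h').$$
Then the conditional expectation of $\exp(\tilde\psi(h_{j+1},\nu_{j+1})-I_j)$ is at most $1$. By Jensen's inequality,
\begin{equation}\label{eq:DV}
\E[w_{j+1}I_j]\ge\E\big[w_{j+1}\tilde\psi(h_{j+1},\nu_{j+1})\big].
\end{equation}

Taking $\psi=0$ shows that $\E e^{-I_j}\le1$. Also $\E I_j\le(ds+O(1))/J$, because the sum telescopes and $\int f_J\log f_J\,dm_Y\ge0$. Hence $\E|I_j|=O(1)$, and therefore $w_{j+1}-w_j\to0$ in probability.

Pass to a subsequence along which $\E[w_{j+1}I_j]$ tends to a limit $\mathcal E$, and
$$(t_j,\nu_j,w_j,h_{j+1},\nu_{j+1},w_{j+1})\to(t,\nu,w,h,\nu',w)\qquad\text{in law}.$$
Then $h$ has law $\mu$ and is independent of $(t,\nu,w)$, and $\nu,\nu'$ have the same law. The conditional law of $\omega_{j+1}$ given $(j,z_j,h_{j+1})$ is $h_{j+1}\nu_j$, and these data determine $z_{j+1}$. Hence $\E[h_{j+1}\nu_j\mid\nu_{j+1}]=\nu_{j+1}$. So Lemma \ref{lem:schubert} applies to $(\nu,h,\nu')$.

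By \eqref{eq:DV}, $\mathcal E\ge\E[w\tilde\psi(h,\nu')]$ for continuous $\psi$. This inequality survives bounded pointwise limits, so it holds for all bounded Borel $\psi$. When $Z(\nu')$ is a Schubert set with flag manifold $\mathcal F$, take
$$
\psi(h,\nu')=\log\frac{d(h_*m_{\mathcal F})}{dm_{\mathcal F}}(Z(\nu')),
$$
and otherwise take $\psi=0$. Since $\mu*m_{\mathcal F}=m_{\mathcal F}$, we have $\tilde\psi=\psi$. By Lemma \ref{lem:schubert} and independence,
$$
\mathcal E\ge\E[w\,c(h,Z(\nu))]=L\,\E[w\,e_L(Z(\nu))].
$$

By hypothesis, each slow point has an open neighbourhood $\mathcal U$ such that the open condition ``$(t,\nu)\in\mathcal U$ and $w>0$'' has probability zero in the limit. Countably many such neighbourhoods cover the slow points. Thus $e_L(Z(\nu))+\Phi'(t)\ge0$ almost surely on $\{w>0\}$. It follows that $\mathcal E+L\,\E[w\Phi'(t)]\ge0$, and \eqref{eq:telescope} completes the proof.
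\end{proof}

\subsection{Proof of Theorem \ref{thm:entropy} in rank one}
We need two algebraic observations.

\begin{Lemma}\label{lem:algebra}
Suppose that we are in case {\rm(R)}.
\begin{enumerate}
\item If $M$ is a non-trivial irreducible $S$-module with top eigenvalue $\lambda$, then $\lambda\dim M\ge\varrho$.
\item If $\fg'$ is the sum of the non-trivial irreducible submodules of $\fg$, then $\fg'+[\fg',\fg']=\fg$. In particular, $V$ has a non-trivial summand.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Let $0\ne w\in M_\lambda$, and note that $\lambda>0$. Let $0\ne X\in\fs_{-i}$ with $i\in\{1,2\}$, and let $\bar X\in\fs_i$ be its image under the Cartan involution. Then $[\bar X,X]$ is a non-zero multiple of $A_0$, and $\bar Xw=0$. So $\bar XXw\neq0$, and hence $Xw\ne0$. It follows that $\dim M_{\lambda-i}\ge\dim\fs_i$. As $A_0$ has trace zero on $M$,
$$\lambda\dim M=\sum_{\lambda'}(\lambda-\lambda')\dim M_{\lambda'}\ge\varrho.$$

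(2) We have $\fg=\fg'\oplus\mathfrak z$, where $\mathfrak z$ is the centraliser of $\fs$, and $[\mathfrak z,\fg']\subset\fg'$. So $\mathfrak i=\fg'+[\fg',\fg']$ is normalised by $\mathfrak z$, and $[\fg',\fg]\subset\mathfrak i$. Thus $\mathfrak i$ is an ideal containing $\fs$, and $\mathfrak i=\fg$ by Assumption 1. Since $\fh$ is a proper subalgebra, $\fg'\not\subset\fh$.
\end{proof}

Let $\beta=1$, fix $\delta\in(0,\frac12)$, and put
$$
T=\frac d{(1-\delta)\varrho},\qquad\Phi(t)=d+\delta-(1-\delta)\varrho t .
$$
Then $\Phi(t)\ge\max(0,d-\varrho t)+\delta$ on $[0,T]$. For large $L$ we have $e_L(\text{point})\ge(1-\delta)\varrho$. So at a slow point $(t,\nu)$ we must have $Z(\nu)=\partial$, that is, $W(\fu^\circ,\nu)=\fg$. Each irreducible summand of $\fg$ is then spanned by the translates of its top eigenspace over $\supp\nu$. Let $V^i$ be the irreducible summands of $V$, with top eigenvalues $\lambda_i\ge0$.

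Suppose first that $\lambda_it\ge1$ for every non-trivial $V^i$. Let $\fu$ be the sum of the top eigenspaces of the non-trivial summands of $\fg$. Then $\fu\subset\fu_{t,0}$ and $W(\fu,\nu)=\fg'$. By Lemma \ref{lem:algebra}(2) and Proposition \ref{prop:density}(2), we have $\phi_j\le\iota$ near $(t,\nu)$.

Otherwise $\lambda_kt<1$ for some non-trivial $V^k$. The space $W(\fu_{t,\tau},\nu)$ contains $\fh$, and it contains $V^i$ as soon as $\tau\ge1-\lambda_it$. By Lemma \ref{lem:algebra}(1),
\begin{align*}
\int_0^\infty\codim W(\fu_{t,\tau},\nu)\,d\tau&\le\sum_i\max(0,1-\lambda_it)\dim V^i\\
&\le d-t\lambda_k\dim V^k\le d-\varrho t .
\end{align*}
By Proposition \ref{prop:density}(1), $\phi_j\le\max(0,d-\varrho t)+\iota$ near $(t,\nu)$.

In both cases $\phi_j\le\Phi(t_j)$ near $(t,\nu)$, provided that $L$ is large. For $j=\lfloor Ts/L\rfloor$, Proposition \ref{prop:compare} now gives $\phi_j\le2\delta$ with high probability. Since $\delta$ is arbitrary, this proves the theorem in case (R).\qed

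\subsection{Proof of Theorem \ref{thm:entropy} in case (D)}
Here there are intermediate Schubert sets, and we treat them by induction on the radius. The modules $\fh$ and $V$ are copies of $\mathfrak{sl}_n(\R)$, with eigenvalues $n,0,-n$, and $d/\varrho=1+1/n$. The point of the next lemma is that the number of directions in which smoothness may fail equals the entropy $e(Z)$.

\begin{Lemma}\label{lem:linear}
Suppose that $Z(\nu)$ is a Schubert set other than a point. Then
$$W(\fh_{\ge0},\nu)=\fh,\qquad W(V_{\ge0},\nu)=V,\qquad\dim V/W(V_n,\nu)=e(Z(\nu)).$$
\end{Lemma}

\begin{proof}
Let $M=\mathfrak{sl}_n(\R)$ and $\omega=\ker\ell$. Then $M_n(\omega)=\{w\otimes\ell:\ell(w)=0\}$, and $M_{\ge0}(\omega)$ is its annihilator for the trace form. For $\omega\ne\omega'$ we have $M_n(\omega)\cap M_n(\omega')=0$, and so $M_{\ge0}(\omega)+M_{\ge0}(\omega')=M$. If $\nu$ were a point mass, $Z(\nu)$ would be a point. So $\supp\nu$ contains two points, and the first two claims follow.

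Write $Z(\nu)=\PP(E)$. A matrix $X\in\mathfrak{gl}_n(\R)$ annihilates $W(M_n,\nu)$ if and only if $\ell X\in\R\ell$ for all $\ell\in E$, that is, if and only if $X$ acts on $E$ as a scalar. These matrices form a space of dimension $n\codim E+1$. So $W(M_n,\nu)$ has codimension $n\codim E$ in $M$, which is $e(Z(\nu))$ by \eqref{eq:e}.
\end{proof}

Fix $\delta\in(0,\frac12)$ and $\sigma\le\delta^2$ with $1/\sigma$ a positive integer. Again let $T=d/((1-\delta)\varrho)$. The convex function $F(x)=\delta\log(1+e^{x/\delta})$ satisfies $F(x)\ge\max(0,x)$ and $0<F'<1$. Moreover,
\begin{equation}\label{eq:F}
F(x)-F(x-\sigma)\ge\sigma e^{-\sigma/\delta}F'(x)\ge\sigma(1-\delta)F'(x).
\end{equation}
For $1\le i\le1/\sigma$ put
$$
x_i(t)=\big(1+\tfrac1n\big)i\sigma-(1-\delta)t,\qquad\Phi_i(t)=\varrho F(x_i(t))+d\sigma+i\sigma^2 .
$$
Take $L$ large in terms of $\delta$ and $\sigma$. We prove by induction on $i$ the statement
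\begin{equation*}
\text{for $\beta=i\sigma$, with high probability }\ \phi_j\le\Phi_i(t_j)+\sigma^2/2.\tag{$*_i$}
\end{equation*}
For $i=1/\sigma$ we have $x_i(T)=0$. So this last case gives $\phi_j\le O(\delta)$ at $j=\lfloor Ts/L\rfloor$, which is the theorem. Statement $(*_1)$ follows from \eqref{eq:reg}. The induction step rests on the fact that, at a slightly coarser scale, the walk looks like a walk of larger radius which started later.

\begin{Lemma}\label{lem:restart}
Let $i\ge2$ and $\beta=i\sigma$, and assume $(*_{i-1})$. Then for $t_j\ge\sigma$, with high probability,
$$\phi_j(\beta-\sigma)\le\Phi_{i-1}(t_j-\sigma/n)+\sigma^2/2+\iota .$$
\end{Lemma}

\begin{proof}
Put $\epsilon'=e^{-(\beta-\sigma)s}$, and let $v'$ be an independent copy of $v$. For $j_0<j$, put $g=h_j\cdots h_{j_0+1}$ and $t'=t_j-t_{j_0}$. We first show that, with high probability, there is a factorisation
\begin{equation}\label{eq:factor}
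\begin{gathered}
\exp(\epsilon'v')=\exp(X)\,b,\qquad X\in\fg_n(\omega_{j_0}),\\
|X|\le\epsilon'e^{\iota s},\qquad gbg^{-1}\in B(\epsilon'e^{\iota s}),
\end{gathered}
\end{equation}
where $X$ and $b$ are functions of $v',h_1,\dots,h_j$, and $\iota$ does not depend on $j_0$.

Write $\omega_j=kQ$ and $\omega_{j_0}=k'Q$ with $k,k'\in K$. Then $k^{-1}gk'=\Delta u_0$, where $u_0\in\exp\fs_n$ and $\Delta=\diag(\Delta_1,\Delta_2)$ has blocks of sizes $n-1$ and $1$. We have $\|g\|\le e^{(t'+\iota)s}$. The law of large numbers for the cocycle $c(g,\{\omega_{j_0}\})=n\log|\det\Delta_1|$ gives $|\det\Delta_1|\ge e^{((n-1)t'-\iota)s}$ with high probability. Hence
$$\|\Delta_1^{-1}\|\le e^{(-t'+\iota)s},\qquad|\Delta_2|\le e^{\iota s},\qquad\|u_0^{\pm1}\|\le e^{\iota s}.$$
In particular, conjugation by $\Delta$ expands block lower triangular matrices by at most $e^{\iota s}$.

The element $u_0k'^{-1}\exp(\epsilon'v')k'u_0^{-1}$ of $\SL_n(\R[\mathbf i])$ is within $\epsilon'e^{\iota s}=o(1)$ of the identity. So it factors as $u_1b_1$, with $u_1\in\exp\fg_n$ and $b_1$ block lower triangular, both within $O(\epsilon'e^{\iota s})$ of the identity. Since $u_0$ and $u_1$ commute, we may take $\exp X=k'u_1k'^{-1}$ and $b=k'u_0^{-1}b_1u_0k'^{-1}$. Then $gbg^{-1}=k\Delta b_1\Delta^{-1}k^{-1}$, which proves \eqref{eq:factor}. We put $X=0$ when these estimates fail.

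Let $\iota_0$ be a value of $\iota$ valid in both \eqref{eq:expand} and \eqref{eq:factor}. Choose $j_0=\lceil(\sigma/n+3\iota_0)s/L\rceil$, which is less than $j$ for large $L$ and $s$. Put $r=\epsilon'e^{\iota_0s}$, and consider
$$
\hat z=z_{j_0}\exp(X)g^{-1},\qquad\tilde z=z_{j_0}\exp(\epsilon'v')g^{-1}.
$$
With high probability, $\tilde z\in\hat zB(r)$ and $|\Ad(g_{j_0})^{-1}X|\le\epsilon e^{-\iota_0s}$. Condition on $v',h_1,\dots,h_j$, which are independent of $z_0$. By \eqref{eq:reg}, the law of $\hat z$ differs from $\Lambda_j$ by $o(1)$ in total variation.

On the other hand, given $z_{j_0}$, the point $\tilde z$ is the position at step $j-j_0-1$ of the walk with centre $z_{j_0}$ and radius $\epsilon'$. Here $h_{j_0+1}$ plays the role of $h_0$. The centres $z_{j_0}$ are tight, and $\Phi_{i-1}$ is $\varrho$-Lipschitz. Put
$$\Theta=\Phi_{i-1}(t_j-\sigma/n)+\sigma^2/2+4\varrho\iota_0 .$$
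By $(*_{i-1})$, we have $\PP(\tilde z\in E)\to0$ uniformly over sets $E$ with $m_Y(E)\ll e^{-\Theta s}$.

Let $E_0=\{y:\Lambda_j(yB(r))>e^{\Theta s}m_G(B(r))\}$. Taking a maximal disjoint family of sets $yB(r)$ with $y\in E_0$, we see that $m_Y(E_0B(r))\ll e^{-\Theta s}$. Therefore
$$\Lambda_j(E_0)\le\PP(\tilde z\in E_0B(r))+o(1)\to0.$$
This says that $\phi_j(\beta-\sigma-\iota_0)\le\Theta$ with high probability. Now apply \eqref{eq:lip}.
\end{proof}

Assume $(*_{i-1})$ and let $\beta=i\sigma$. We verify the hypotheses of Proposition \ref{prop:compare} for $\Phi_i$. For $t\le\sigma$ we have $\Phi_i(t)\ge d\beta+\sigma^2$, so by \eqref{eq:reg} there is nothing to check.

Let $(t,\nu)$ be slow with $t>\sigma$, and write $Z=Z(\nu)$ and $x=x_i(t)$. Then
$$e(Z)\le(1-\delta)\varrho F'(x)+\iota<\varrho ,$$
so $Z$ is not a point. We have $V_n\subset\fu_{t,\tau}$ for $\tau\ge\beta-\sigma$, and $V_{\ge0}\subset\fu_{t,\tau}$ for $\tau\ge\beta$. By Lemma \ref{lem:linear},
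$$\int_{\beta-\sigma}^\infty\codim W(\fu_{t,\tau},\nu)\,d\tau\le\sigma e(Z).$$
Also $x_{i-1}(t-\sigma/n)\le x-\sigma$. Combining Proposition \ref{prop:density}(1), Lemma \ref{lem:restart} and \eqref{eq:F}, we find that near $(t,\nu)$,
\begin{align*}
\phi_j&\le\varrho F(x-\sigma)+\sigma(1-\delta)\varrho F'(x)+d\sigma+(i-\tfrac12)\sigma^2+\iota\\
&\le\Phi_i(t)-\sigma^2/2+\iota .
\end{align*}
For large $L$ this gives $\phi_j\le\Phi_i(t_j)$ near $(t,\nu)$. Proposition \ref{prop:compare} yields $(*_i)$, and the proof of Theorem \ref{thm:entropy} is complete.\qed

\section{Return to the examples}\label{sec:examples}

For each corollary we identify $S$, compute $d$ and $a$, and apply Theorem \ref{thm:optimal}.

\subsection{Proof of Corollary \ref{cor:forms}}
{\it Lorentzian forms.} The group $G=\SL_n(\R)$ is simple, $H=\SO(n-1,1)$, and $S=H^\circ$. We have $d=(n-1)(n+2)/2$ and $a=n-2$.

For the comparison with \eqref{eq:GGN}, let $\Gamma=\SL_n(\Z)$. Through the Epstein zeta functions, $L^2_0(Y)$ weakly contains $L^2(\PP^{n-1}(\R))$. The spherical matrix coefficient of this representation at $a_t$ is the average of $|a_tw|^{-n/2}$ over unit vectors $w$, which is $\gg e^{-t}$. Hence $\theta\le1/(n-2)$.

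\subsection{Proof of Corollary \ref{cor:frames}}
{\it Frames.} The group $G=\SO(n,1)^\circ$ is simple, and $S=H=\SO(k,1)^\circ$. We have $d=(n(n+1)-k(k+1))/2$ and $a=k-1$. The hyperboloid is the case $k=n-1$.

\subsection{Proof of Corollary \ref{cor:bianchi}}
{\it The complex plane.} Here $G=\SL_2(\C)\ltimes\C^2$ and $S=H=\SL_2(\C)$, so Assumption 1 holds and $d=a=4$. The group $S$ has a spectral gap on $L^2_0(\SL_2(\mathcal I)\backslash\SL_2(\C))$. On the orthogonal complement of this space in $L^2_0(Y)$ it is tempered, by Kazhdan's argument \cite[\S5.2]{GGN}. So Assumption 2 holds.

\subsection{Proof of Corollary \ref{cor:det}}
{\it Determinant one.} Here $S=H$ is the diagonal copy of $\SL_n(\R)$, $d=n^2-1$ and $a=n(n-1)$. We are in case (R) for $n=2$, and in case (D) with $\mathbf i^2=1$ for $n\ge3$.

\subsection{Proof of Proposition \ref{prop:counter}}
{\it Integral targets.} In both cases $X$ is a $G$-orbit in $\R^{n_0}$ and $\Gamma\subset\SL_{n_0}(\Z)$; in the first we regard $\R^n$ as an affine hyperplane of $\R^{n+1}$. If $\dist(\gamma^{-1}x,x_0)\le\epsilon$, then $|x-\gamma x_0|\ll\epsilon\|\gamma\|$. Since $\gamma x_0$ is integral and $x$ is not, $\|\gamma\|\gg_x\epsilon^{-1}$. Hence $\kappa_\Gamma(x,x_0)\ge1$.

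In the first case $d=n$ and $a(H)=n(n-1)$. In the second case $H^\circ=\SO(p,p)^\circ$, $d=2p$ and $a(H)=p(p-1)$. So $d/a(H)<1$ in the stated ranges. In both cases $H^\circ$ is simple and satisfies Assumptions 1 and 2.

\end{document}
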